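\documentclass[10pt,onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Beyond the Odlyzko bounds: discriminants of division algebras and the coding gain of multiblock lattice codes}
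\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coding gain of a multiblock space-time code built from a division algebra is governed by the discriminant of an order. Linowitz, Satriano and Vehkalahti bounded this discriminant from below. As the degree of the center grows, their bounds have Odlyzko's exponential rates $60.83\ldots$ and $22.38\ldots$. We prove unconditionally that both rates can be increased, for division algebras of every degree and signature, and in particular for number fields. More generally, a zero-free half-plane $\re s>\theta$ for the Dedekind zeta function gives rates $A_\theta$ and $B_\theta$ through the explicit formula, and we show that these can be strictly increased whenever $\theta>5/6$. This range includes the half-plane $\theta=7/8$ recently announced for all number fields, for which $A_\theta=83.92\ldots$ and $B_\theta=26.89\ldots$. The increase is explicit but extremely small. It comes from a Weyl bound for Dedekind zeta functions that is uniform in the degree.
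\end{abstract}

\section{Introduction}

Let $L\subset M_{n\times nm}(\C)$ be a lattice, scaled to have covolume one in its real span. Write its elements as $X=(X_1,\dots,X_m)$ with $X_i\in M_n(\C)$. The \emph{normalized minimum determinant} of $L$ is
$$
\delta(L)=\inf_{0\ne X\in L}\ \prod_{i=1}^m|\det X_i|.
$$
If $L$ is used as a code for $n$ transmit antennas over $m$ independently Rayleigh faded blocks, then $\delta(L)$ controls the worst pairwise error probability at high signal-to-noise ratio. One would like to know how large it can be as $m$ grows.

The standard lattices with $\delta(L)>0$ come from a $\Z$-order $\Lambda$ in a central division algebra $\A$ of degree $n$ over a number field $K$. For these, $\delta(L)$ is a normalizing constant times a negative power of the discriminant $d(\Lambda/\Z)$. Upper bounds for the coding gain are therefore lower bounds for discriminants.

For $n=1$ this connection was exploited in \cite{FOV}, and for a fixed center it was studied in \cite{VHLR} and \cite{VHO}. Linowitz, Satriano and Vehkalahti \cite{LSV} allowed the center to vary. Their lower bound for $|d(\Lambda/\Z)|^{1/n^2}$ is the Odlyzko bound for $K$ multiplied by a bounded factor. For a center of degree $d=r_1+2r_2\to\infty$ it reads
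\begin{equation}\label{old}
|d(\Lambda/\Z)|^{1/n^2}\ge(4\pi e^{1+\gamma})^{r_1}(4\pi e^{\gamma})^{2r_2}e^{-o(d)},
\end{equation}
where $\gamma$ is Euler's constant. The two constants in \eqref{old} go back to the work of Odlyzko, Serre and Poitou in the 1970s; see \cite{Odl} and \cite{Poitou}. They are the exact limit of the explicit formula method when the zeros of $\zeta_K$ may lie anywhere in the critical strip. Under the generalized Riemann hypothesis (GRH) they become $215.33\ldots$ and $44.76\ldots$.

Recent preprints narrow the strip. OpenAI \cite{OAI} obtained the zero-free half-plane $\re s>7/8$ for Dirichlet $L$-functions. Cureton and Thorner \cite{CT} obtained $\re s>31/32$ for all Dedekind zeta functions, and Liu \cite{Liu} replaced $31/32$ by $0.87488\ldots$. Further small refinements have been announced; see \cite{CW}. It is routine to insert a half-plane $\re s>\theta$ into the explicit formula. This replaces the constants in \eqref{old} by numbers $A_\theta$ and $B_\theta$, which we regard as the present state of the art. To our knowledge, no larger constants have been obtained for any $\theta$, including $\theta=1$.

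In this work we obtain larger ones. For every $\theta\in(5/6,1]$ we find an explicit $\eta(\theta)>0$ such that
\begin{equation}\label{new}
|d(\Lambda/\Z)|^{1/n^2}\ge A_\theta^{r_1}B_\theta^{2r_2}e^{\eta(\theta)d-o(d)}
\end{equation}
whenever $\zeta_K$ has no zeros with $\re s>\theta$. For $\theta=1$ there is no hypothesis, and none of the preprints above is used. The underlying inequality, Theorem \ref{main}, holds in every degree and strengthens the main theorems of \cite{LSV}.

The idea is as follows. The explicit formula discards a sum over zeros, and this loses nothing only if almost all zeros of bounded height lie on the two edges of the strip. In that case $\zeta_K(\frac12+it)$ has size about $t^{(\theta-1/2)d/2}$. We show that its size is at most about $t^{d/6}$, with a constant that is only exponential in $d$. For a fixed field the exponent $d/6$ is due to Heath-Brown \cite{HB88}. The uniformity in $d$ is what we add, and it is what the application needs. Our proof combines Hecke's integral over ideal lattices with Weyl differencing of a single Gaussian. It can be viewed as a version of the short mean value approach to the Weyl bound \cite{HB78}. The passage from growth on the critical line to the position of zeros is an idea of Littlewood \cite{Lit}; compare also \cite{HB92}.

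Section \ref{motivation} recalls the explicit formula and its limits. Section \ref{prelim} finds the least discriminant of a division algebra with given center and signature. Section \ref{bounding} contains the main results, and Section \ref{guide} turns them into numerical bounds and bounds for codes.

The weakness of \eqref{new} is that $\eta(\theta)$ is far too small to affect any table. It shows that the explicit formula bounds are not asymptotically sharp, but it does not come near the GRH constants. The numerically visible gain in Section \ref{guide} comes from the half-plane of \cite{Liu}.

\section{Connection to the discriminant bounds in number fields}\label{motivation}

Throughout, $K$ has degree $d$ and signature $(r_1,r_2)$. We put $D=|d(\OO_K/\Z)|$ and $\Delta=D^{1/d}$. The nontrivial zeros of $\zeta_K$ are written $\rho=\frac12+b_\rho+it_\rho$ and are counted with multiplicity.

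\begin{definition}
Let $\frac12\le\theta\le1$ and $a=\theta-\frac12$. We say that $K$ satisfies $H(\theta)$ if $\zeta_K$ has no zeros with $\re s>\theta$. Equivalently, $|b_\rho|\le a$ for all $\rho$.
\end{definition}

Every field satisfies $H(1)$. The main theorem of the preprint \cite{Liu} states that every field satisfies $H(0.87489)$, and hence $H(7/8)$.

We use Weil's explicit formula in the form given in \cite[Section 2]{Odl}. Let $F$ be real, even and differentiable, with $F(0)=1$. Suppose that $F$ and $F'$ are $O(e^{-(1/2+\eps)|x|})$ for some $\eps>0$, and put $\Phi(s)=\int_\R F(x)e^{(s-1/2)x}dx$. Then
\begin{equation}\label{explicit}
\begin{aligned}
\log D={}&d\Big(\gamma+\log8\pi-\int_0^\infty\frac{1-F(x)}{2\sinh(x/2)}dx\Big)+r_1\int_0^\infty\frac{F(x)}{2\cosh(x/2)}dx\\
&-4\int_0^\infty F(x)\cosh(x/2)\,dx+2\sum_{\fp}\sum_{j\ge1}\frac{\log N\fp}{N\fp^{j/2}}F(j\log N\fp)+\sum_\rho\re\Phi(\rho).
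\end{aligned}
\end{equation}

Under $H(\theta)$, the classical method chooses $F\ge0$ with $\re\Phi\ge0$ on the strip $|\re s-\frac12|\le a$ and drops the sum over zeros. The Fourier transform of $F(x)\cosh ax$ is then nonnegative, so $F(x)\le\sech ax$. Hence the first line of \eqref{explicit} is at most $r_1\log A_\theta+2r_2\log B_\theta$, where
\begin{equation}\label{AB}
\log B_\theta=\gamma+\log8\pi-\int_0^\infty\frac{1-\sech ax}{2\sinh(x/2)}dx,\qquad
\log A_\theta=\log B_\theta+\int_0^\infty\frac{\sech ax}{2\cosh(x/2)}dx.
\end{equation}
No test function of this kind gives better rates. Both constants decrease with $\theta$.

\begin{table}[!h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$\theta$ & $1$ & $7/8$ & $1/2$ (GRH)\\
\hline
$A_\theta$ & $60.83\ldots$ & $83.92\ldots$ & $215.33\ldots$\\
\hline
$B_\theta$ & $22.38\ldots$ & $26.89\ldots$ & $44.76\ldots$\\
\hline
\end{tabular}
\caption{The limits of the explicit formula method}
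\end{table}

For $\theta=1$ the two integrals in \eqref{AB} equal $\log2$ and $1$. For $\theta=7/8$, the substitution $c=\cosh(x/8)$ turns the first into
$$
\int_1^\infty\frac{(2c+1)^2\,dc}{c^2(c+1)(2c^2-1)(4c^2-3)}
=\frac13-2\log2+\frac{16}{3\sqrt3}\log(2+\sqrt3)-2\sqrt2\log(1+\sqrt2)=0.509316\ldots,
$$
and the residue theorem evaluates the second as $2\pi\big(\sqrt{2+\sqrt2}-\frac53\big)=1.137837\ldots$.

\section{Algebraic preliminaries}\label{prelim}

Let $\A$ be a central division algebra of degree $n\ge1$ over $K$, ramified at exactly $\omega$ real places. If $\omega>0$, then $n$ is even. Put
\begin{equation}\label{lambda}
(\lambda_1,\lambda_2)=\begin{cases}
(1-\frac1n,\,1-\frac1n)&\text{if $\omega=0$ or $4\mid n$},\\
(1-\frac1n,\,1-\frac2n)&\text{if $n\equiv2\bmod4$ and $\omega$ is odd},\\
(1-\frac2n,\,1-\frac2n)&\text{if $n\equiv2\bmod4$ and $\omega>0$ is even}.
\end{cases}
\end{equation}
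Let $P_1,P_2$ be two distinct prime ideals of $\OO_K$ of smallest norms, and call these norms $q_1\le q_2$.

\begin{theorem}\label{local}
Every $\Z$-order $\Lambda$ of $\A$ satisfies $|d(\Lambda/\Z)|^{1/n^2}\ge Dq_1^{\lambda_1}q_2^{\lambda_2}$. Equality holds for the maximal orders of some division algebra with the same center, degree and ramified real places.
\end{theorem}

\begin{proof}
We may assume that $\Lambda$ is maximal. We use the following facts from \cite[Section 32]{Reiner}. The Hasse invariants $\iota_v\in\frac1n\Z/\Z$ of $\A$ sum to zero and generate $\frac1n\Z/\Z$. Conversely, every finitely supported family with these properties occurs, provided that it has order at most $2$ at real places and vanishes at complex places. If $m_\fp$ is the order of $\iota_\fp$, then $|d(\Lambda/\Z)|^{1/n^2}=D\prod_\fp N\fp^{1-1/m_\fp}$.

Exactly $n(1-1/m_\fp)$ of the integers $1\le j<n$ satisfy $j\iota_\fp\ne0$. Therefore
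$$
\prod_\fp N\fp^{\,n(1-1/m_\fp)}=\prod_{j=1}^{n-1}Q_j,\qquad Q_j=\prod_{\fp:\ j\iota_\fp\ne0}N\fp.
$$
If $2j\ne n$, then the numbers $2j\iota_v$ are not all zero, vanish at the infinite places, and sum to zero. At least two finite primes therefore occur in $Q_j$, and $Q_j\ge q_1q_2$.

If $2j=n$, then $j\iota_v$ is nonzero at a positive even number of places. The number of real places among them is $\omega$ if $j$ is odd and $0$ if $j$ is even. So $Q_{n/2}$ is at least $q_1q_2$, $q_1$ and $1$ in the three cases of \eqref{lambda}. This proves the inequality.

For equality, let the only finite ramification be at $P_1$ and $P_2$. Take the invariants there to be $\frac1n$ and $\frac\omega2-\frac1n$ in the first two cases, and $\pm\frac2n$ in the third.
\end{proof}

\begin{remark}\label{exponents}
The case $\omega=0$ is known \cite{VHLR}, \cite[Theorem 5.1]{LSV}. The count over $j$ is the one behind the Riemann--Hurwitz formula for cyclic covers. For $n=2m$ with $m$ odd, \cite[Theorem 5.1]{LSV} has the exponent $m(m-1)$ where Theorem \ref{local} gives the sharp exponent $n^2(1-2/n)=4m(m-1)$.
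\end{remark}

\section{Bounding the $\Z$-discriminant of an order}\label{bounding}

Call $f:\R\to[0,\infty)$ \emph{admissible} if it is even, positive definite and of class $C^2$, with $f(0)=1$ and $|f''(0)|<100$. With $a=\theta-\frac12$, define
\begin{align*}
E_\theta(f)={}&r_1\log A_\theta+2r_2\log B_\theta-\int_0^\infty\frac{1-f(x)}{\cosh ax}\Big(\frac d{2\sinh(x/2)}+\frac{r_1}{2\cosh(x/2)}\Big)dx\\
&-4\int_0^\infty f(x)\frac{\cosh(x/2)}{\cosh ax}\,dx,\\
C_f(q)={}&2\sum_{j\ge1}\frac{\log q}{q^{j/2}}\,\frac{f(j\log q)}{\cosh(aj\log q)},\qquad
G_f(\lambda)=\inf_q\big(\lambda\log q+C_f(q)\big).
\end{align*}
Here $q$ runs over the prime powers, and the value $E_\theta(f)=-\infty$ is allowed. Note that $G_f(\lambda)\ge0$ for $\lambda\ge0$.

\begin{theorem}\label{main}
Let $5/6<\theta\le1$ and
$$
\eta(\theta)=\exp\big(-\exp\big(21(\theta-5/6)^{-2}\big)\big).
$$
Let $K$ be a number field of degree $d$ satisfying $H(\theta)$, which is no restriction if $\theta=1$. Let $\Lambda$ be a $\Z$-order in a central division algebra of degree $n\ge1$ over $K$, and let $\lambda_1,\lambda_2$ be given by \eqref{lambda}. Then for every admissible $f$,
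$$
\frac1{n^2}\log|d(\Lambda/\Z)|\ge E_\theta(f)+G_f(\lambda_1)+G_f(\lambda_2)+\eta(\theta)\,d.
$$
\end{theorem}

\begin{theorem}\label{weyl}
Let $K$ be any number field, let $t\in\R$, and put $\tau=\max(|t|,1000)$. Then
$$
|\zeta_K(\tfrac12+it)|\le\Big(10\,\Delta^{1/2}\,\tau^{1/6}\,(1+\log\Delta\tau)^2\Big)^d.
$$
\end{theorem}

\begin{remark}
Take $\theta=1$ and $f(x)=9u^{-6}(\sin u-u\cos u)^2$, where $u=x\sqrt y$ and $0<y\le2$. This function is admissible, and $E_1(f)$ is the logarithm of the Odlyzko bound used in \cite{LSV}. The bounds behind \cite[Theorems 6.1--6.3]{LSV} then result from Theorem \ref{main} by omitting $\eta(1)d$, truncating $C_f$, and lowering the exponents as in Remark \ref{exponents}. The balancing of $\lambda\log q$ against $C_f(q)$ is taken from that paper.
\end{remark}

\subsection{Four technical lemmas}

Let $K_\R=\prod_vK_v$, where $v$ runs over the infinite places, and let $e_v=[K_v:\R]$. With $|\cdot|$ the usual absolute value, put
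$$
\Tr x=\sum_ve_v\re x_v,\qquad\|x\|^2=\sum_ve_v|x_v|^2,\qquad N(x)=\prod_v|x_v|^{e_v}.
$$
Real numbers are embedded diagonally. Let $dx$ be the Lebesgue measure attached to $\|\cdot\|$; at a complex place it is twice the area measure. Put $d^\times x=dx/N(x)$, and for a Schwartz function $\phi$ write
$$
\hat\phi(\xi)=\int_{K_\R}\phi(x)e^{-2\pi i\Tr(x\xi)}dx,\qquad\tilde\phi(s)=\int_{K_\R}\phi(x)N(x)^sd^\times x.
$$
A fractional ideal $\fa$ has covolume $\sqrt D\,N\fa$. Its dual lattice is $\fa^{-1}\fd^{-1}$, where $\fd$ is the different. A prime on a sum means that $0$ is omitted.

\begin{lemma}\label{count}
Let $\fc$ be a fractional ideal. For each $v$, let $g_v:(0,\infty)\to[0,\infty)$ be continuous and decreasing, with limit $0$ at infinity. Then
$$
\sideset{}{'}\sum_{\nu\in\fc}\prod_vg_v(|\nu_v|)\le\frac{3^d}{N\fc}\prod_v\int_0^\infty g_v(r)\,d(r^{e_v}).
$$
\end{lemma}

\begin{proof}
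Each $g_v$ is a positive superposition of indicator functions of intervals $(0,b_v]$, so it suffices to treat these. Define $k>0$ by $k^dN\fc=\prod_vb_v^{e_v}$. Nonzero elements of $\fc$ have norm at least $N\fc$. If $k<1$, the sum is therefore empty. For the same reason, the open boxes of radii $b_v/2k$ centered at the points of $\fc$ are disjoint. Those centered at the points being counted lie in the box of radii $b_v(1+1/2k)$. Comparing volumes, there are at most $(2k+1)^d\le3^dk^d$ of them when $k\ge1$.
\end{proof}

We next recall Hecke's integral. Let $\mathcal X$ be the group of lattices $L=y\fa$, where $y\in K_\R^\times$ and $\fa$ is a fractional ideal. It is a union of copies of $K_\R^\times/\OO_K^\times$, one for each ideal class. Give it the Haar measure $dL$ induced by $d^\times y$, and let $c=c(L)$ denote the covolume. The map sending $L$ to its dual $L^*$ preserves $dL$ and inverts $c$. By the unit theorem, the image of $dL$ under $c$ is $V\,dc/c$ for some $0<V<\infty$. Unfolding the sum over units gives
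\begin{equation}\label{hecke}
\int_{\mathcal X}\sideset{}{'}\sum_{x\in L}\phi(x)\,c^s\,dL=D^{s/2}\zeta_K(s)\tilde\phi(s)\qquad(\re s>1).
\end{equation}
Put $\Theta(L)=\sum_{x\in L}\phi(x)$, let $0<c_1\le c_2$, and apply Poisson summation in the range $c<c_1$. We obtain
\begin{equation}\label{split}
\begin{aligned}
D^{s/2}\zeta_K(s)\tilde\phi(s)={}&\int_{c>c_2}\sideset{}{'}\sum_{x\in L}\phi(x)\,c^sdL+\int_{c>1/c_1}\sideset{}{'}\sum_{x\in L}\hat\phi(x)\,c^{1-s}dL\\
&+\int_{c_1\le c\le c_2}\Theta(L)\,c^sdL-V\phi(0)\frac{c_2^s}s+V\hat\phi(0)\frac{c_1^{s-1}}{s-1}.
\end{aligned}
\end{equation}
The three integrals are entire, so \eqref{split} holds for $\re s>0$, $s\ne1$.

For the rest of this subsection fix $t\ge1000$ and set
$$
\alpha=t^{2/3},\quad\beta=\frac t{2\pi},\quad R=\sqrt{\alpha^2+\beta^2},\quad\eps=\frac1{\log\Delta t},\quad\sigma=1+\eps,
$$
$$
M=1+\log\Delta t,\qquad Z=(\sqrt{e\Delta}\,M)^d.
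$$
Then $100\le\alpha\le\beta$, $\eps<1/6$ and $M>7.9$. Since $\zeta_K(\sigma)\le\zeta(\sigma)^d\le M^d$, we have
\begin{equation}\label{Z}
D^{\sigma/2}t^{d\eps/2}=(e\Delta)^{d/2},\qquad D^{\sigma/2}t^{d\eps/2}\zeta_K(\sigma)\le Z.
\end{equation}

\begin{lemma}\label{gauss}
If $p>0$, $z\in\R$ and $pz^2\le\alpha$, then
$$
\int_{\mathcal X}\sideset{}{'}\sum_{x\in L}e^{-\pi p\|x-z\|^2}\,(p^{d/2}c)^\sigma\,dL\le Z.
$$
Moreover $V\le Z$.
\end{lemma}

\begin{proof}
By \eqref{hecke}, the integral equals $D^{\sigma/2}\zeta_K(\sigma)p^{d\eps/2}\prod_v\mathbb E|x_v|^{e_v\eps}$. The expectation is taken with respect to the probability density $p^{d/2}e^{-\pi p\|x-z\|^2}$. At each place $\mathbb E|x_v|^2=z^2+1/(2\pi p)\le t/p$. Jensen's inequality and \eqref{Z} give the first claim.

Now apply \eqref{split} to $e^{-\pi\|x\|^2}$ with $c_1=c_2=1$ and $s=\sigma$. The left side is at most $Z$ by the first claim, and the right side is at least $V/(\sigma\eps)\ge V$.
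\end{proof}

From now on $\phi$ is the Gaussian
$$
\phi(1+w)=\exp\big(-\pi\alpha\|w\|^2-it\Tr(w-w^2/2)\big),
$$
and $c_1=(\alpha/R^2)^{d/2}$, $c_2=\alpha^{-d/2}$. The phase of $\phi$ cancels that of $N(x)^{it}$ to second order at $x=1$. We will use the bound
\begin{equation}\label{ell}
\log(c_2/c_1)=d\log(R/\alpha)\le dM\le M^d.
\end{equation}

\begin{lemma}\label{mellin}
We have $|\tilde\phi(\frac12+it)|\ge(4\alpha)^{-d/2}$.
\end{lemma}

\begin{proof}
The integral is a product over the places. The factor at $v$ is
$$
\alpha^{-e_v/2}\,\mathbb E\big[|1+w|^{-e_v/2}e^{i\vartheta(w)}\big],\qquad\vartheta(w)=e_vt\big(\log|1+w|-\re(w-w^2/2)\big),
$$
where $w\in K_v$ has probability density $\alpha^{e_v/2}e^{-\pi e_v\alpha|w|^2}$. It suffices to show that the expectation has real part at least $1/2$.

The event $|w|\le\alpha^{-1/2}$ has probability at least $1-e^{-\pi}$. On it $|w|\le0.1$ and $|\vartheta(w)|\le2t|w|^3/2.7<0.75$. It therefore contributes at least $(1-e^{-\pi})\cos(0.75)/1.1>0.63$ to the real part. The part of the complement where $|1+w|\ge1/2$ contributes at most $2e^{-\pi}<0.09$ in absolute value. Where $|1+w|<1/2$, the density is at most $\alpha e^{-\pi\alpha/4}$, and $|1+w|^{-e_v/2}$ has integral at most $2\pi$. This last part contributes less than $0.01$.
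\end{proof}

\begin{lemma}\label{square}
We have
$$
\int_{c_1\le c\le c_2}c\,|\Theta(L)|^2\,dL\le\alpha^{-d/2}Z\,(4M\sqrt\Delta)^d.
$$
\end{lemma}

\begin{proof}
Write $|\Theta(L)|^2=\sum_{h\in L}\sum_{x\in L}\phi(x+h)\overline{\phi(x)}$. As a function of $x$, the summand is a constant of modulus one times
$$
\exp\Big(-\frac{\pi\alpha}2\|h\|^2-2\pi\alpha\|x-1+h/2\|^2+2\pi i\beta\Tr(xh)\Big).
$$
Poisson summation in $x$ gives
$$
c\,|\Theta(L)|^2\le(2\alpha)^{-d/2}\sum_{h\in L}\sum_{\xi\in L^*}W(h,\xi),\qquad
W(h,\xi)=\exp\Big(-\frac{\pi\alpha}2\|h\|^2-\frac\pi{2\alpha}\|\xi-\beta h\|^2\Big).
$$
We integrate the double sum over $c_1\le c\le c_2$ in three parts.

\emph{The term $h=\xi=0$.} This contributes $V\log(c_2/c_1)\le ZM^d$.

\emph{Terms with exactly one of $h,\xi$ equal to zero.} We have $W(h,0)=e^{-\pi p\|h\|^2}$ with $p=R^2/2\alpha$, and $p^{d/2}c\ge2^{-d/2}$ when $c\ge c_1$. By Lemma \ref{gauss}, the terms with $\xi=0$ contribute at most $2^{d\sigma/2}Z\le2^dZ$. The same argument applies to $h=0$, with $p=1/2\alpha$ and $c(L^*)\ge1/c_2$.

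\emph{Terms with $h\ne0$ and $\xi\ne0$.} Extend the integral to all of $\mathcal X$. For $L=y\fa$ write $h=yh_0$ and $\xi=\xi_0/y$, and put $\fb=h_0\fa^{-1}$ and $\nu=h_0\xi_0$. Unfolding as in \eqref{hecke} gives
\begin{equation}\label{off}
\sum_{0\ne\fb\subseteq\OO_K}\ \sideset{}{'}\sum_{\nu\in\fb\fd^{-1}}J(\nu),\qquad J(\nu)=\int_{K_\R^\times}W(y,\nu/y)\,d^\times y.
\end{equation}
The function $J$ is a product of local factors $J_v$. Fix $v$, write $r=|\nu_v|$ and $|y_v|^2=re^u/R$, and let $\psi\in(-\pi,\pi]$ be the argument of $\nu_v/y_v^2$. The local integrand is
$$
\exp\Big(-\frac{\pi e_vr}\alpha(R\cosh u-\beta\cos\psi)\Big),\qquad\text{and}\qquad
R\cosh u-\beta\cos\psi\ge R-\beta+\frac{\beta u^2}2+\frac{2\beta\psi^2}{\pi^2}.
$$
The measure becomes $du$ at a real place and $du\,d\psi$ at a complex place. Put $\mu=\pi(R-\beta)/\alpha=\pi\alpha/(R+\beta)$. Evaluating the Gaussian integrals, we get $J_v\le(2\alpha/\beta r)^{1/2}e^{-\mu r}$ at a real place and $J_v\le(\pi\alpha/2\beta r)e^{-2\mu r}$ at a complex place. In both cases
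$$
J_v\le\big((2\alpha/\beta r)^{1/2}e^{-\mu r}\big)^{e_v}.
$$

Let $\fc=\fb\fd^{-1}$, so that $N\fc=N\fb/D$. For nonzero $\nu\in\fc$ we have $N(\nu)\ge N\fc$, and hence
$$
J(\nu)\le N\fc^{-\eps}(2\alpha/\beta)^{d/2}\prod_vg_v(|\nu_v|),\qquad g_v(r)=(r^{\eps-1/2}e^{-\mu r})^{e_v}.
$$
The integral $\int_0^\infty g_v(r)\,d(r^{e_v})$ equals $\Gamma(\frac12+\eps)\mu^{-1/2-\eps}$ at a real place and $2\Gamma(1+2\eps)(2\mu)^{-1-2\eps}$ at a complex place. Each is at most $(\sqrt\pi\,\mu^{-1/2-\eps})^{e_v}$. Also $\mu\ge1/t$ and $2\pi\alpha/(\beta\mu)=2(R+\beta)/\beta<5$. By Lemma \ref{count} and \eqref{Z}, the sum \eqref{off} is at most
$$
(3\sqrt5)^d\,t^{d\eps}D^\sigma\zeta_K(\sigma)\le(12\sqrt\Delta)^dZ.
$$

The three parts add up to at most $Z\big(M^d+4^d+(12\sqrt\Delta)^d\big)\le Z(4M\sqrt\Delta)^d$.
\end{proof}

\subsection{Proof of Theorem \ref{weyl}}

Rademacher's convexity bound \cite[Theorem 4]{Rad}, with his parameter equal to $1/2$, states that
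\begin{equation}\label{rad}
|\zeta_K(s)|\le3\,\Big|\frac{1+s}{1-s}\Big|\Big(\frac{\Delta|1+s|}{2\pi}\Big)^{d(3/2-\re s)/2}\zeta(3/2)^d\qquad(-\tfrac12\le\re s\le\tfrac32).
\end{equation}
For $|t|\le1000$ this gives $|\zeta_K(\frac12+it)|\le(300\Delta^{1/2})^d$, which suffices. By symmetry we may now assume $t\ge1000$. We estimate the terms of \eqref{split} at $s=\frac12+it$.

For $c>c_2$ we have $c^{1/2}\le c_2^{1/2}(c/c_2)^\sigma$. Lemma \ref{gauss} with $p=\alpha$ and $z=1$ bounds the first integral by $\alpha^{-d/4}Z$.

In suitable orthonormal coordinates $\Tr(w^2)$ is a sum of signed squares. It follows that
$$
|\hat\phi(\xi)|=R^{-d/2}e^{-\pi p\|\xi+\beta\|^2},\qquad p=\alpha/R^2.
$$
Here $p^{d/2}=c_1$ and $p\beta^2\le\alpha$. The same argument bounds the second integral by $R^{-d/2}c_1^{-1/2}Z=\alpha^{-d/4}Z$. Since $V\le Z$, each of the last two terms of \eqref{split} is at most $\alpha^{-d/4}Z/t$.

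By the Cauchy--Schwarz inequality, \eqref{ell} and Lemma \ref{square}, the third integral is at most
$$
\Big(V\log(c_2/c_1)\,\alpha^{-d/2}Z\,(4M\sqrt\Delta)^d\Big)^{1/2}\le\alpha^{-d/4}Z\,(2M\Delta^{1/4})^d.
$$
Adding these estimates and using Lemma \ref{mellin}, we find
$$
\Delta^{d/4}(4\alpha)^{-d/2}|\zeta_K(\tfrac12+it)|\le\alpha^{-d/4}Z\,(3M\Delta^{1/4})^d.
$$
Thus $|\zeta_K(\frac12+it)|\le(6\sqrt e\,\Delta^{1/2}\alpha^{1/4}M^2)^d$. As $\alpha^{1/4}=t^{1/6}$ and $6\sqrt e<10$, the theorem follows.

\subsection{Zeros away from the edges of the strip}

\begin{proposition}\label{zeros}
Let $5/6<\theta\le1$, and put $\kappa=\theta-5/6$ and $T=\exp(10\kappa^{-2})$. If $K$ satisfies $H(\theta)$ and $\Delta\le e^{15}$, then
$$
\sum_{|t_\rho|\le T^2}(a-|b_\rho|)\ge d.
$$
\end{proposition}

\begin{proof}
Note that $T\ge e^{360}$. For real $s>1$, Stark's formula \cite{Stark} reads
\begin{equation}\label{stark}
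\begin{aligned}
\sum_\rho\re\frac1{s-\rho}={}&\frac{\log D}2+\frac1s+\frac1{s-1}+\frac{\zeta_K'}{\zeta_K}(s)\\
&+\frac{r_1}2\Big(\frac{\Gamma'}\Gamma\Big(\frac s2\Big)-\log\pi\Big)+r_2\Big(\frac{\Gamma'}\Gamma(s)-\log2\pi\Big).
\end{aligned}
\end{equation}
Take $s=\frac12+x$ with $x\ge T$. Since $\log u-1/u\le(\Gamma'/\Gamma)(u)\le\log u$ and $|(\zeta_K'/\zeta_K)(s)|\le d\,|(\zeta'/\zeta)(s)|$, the right side is within $6d/x$ of $\frac d2\log(\Delta x/2\pi)$. Each term on the left is $x/(x^2+t_\rho^2)$ times a factor within $2/x$ of $1$. Hence
\begin{equation}\label{S}
\frac d2\log x-d\le\sum_\rho\frac x{x^2+t_\rho^2}\le\frac d2\log x+7d\qquad(x\ge T).
\end{equation}

Put $w_\rho=T/(T^2+t_\rho^2)$ and $g(s)=\zeta_K(s)(s-1)/s$. By \eqref{rad}, $g$ is holomorphic and of polynomial growth in $\re s\ge\frac12$. On the boundary line $|g|=|\zeta_K|$. The Poisson--Jensen inequality for this half-plane gives
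$$
\log g(\tfrac12+T)+\sum_{b_\rho>0}\frac12\log\frac{(T+b_\rho)^2+t_\rho^2}{(T-b_\rho)^2+t_\rho^2}\le\frac1\pi\int_\R\frac T{T^2+t^2}\log|\zeta_K(\tfrac12+it)|\,dt.
$$
The first term is at least $-2/T$. Each summand is at least $2Tb_\rho/(T^2+b_\rho^2+t_\rho^2)\ge2(1-T^{-2})b_\rho w_\rho$. By the symmetry $\rho\mapsto1-\bar\rho$, the sum is at least $(1-T^{-2})\sum_\rho|b_\rho|w_\rho$.

On the right we insert Theorem \ref{weyl}. We have $\tau\le|T+it|$, and the Poisson average of $\log|T+it|$ is $\log2T$. By concavity of the logarithm, the right side is at most
$$
d\Big(\log10+\frac{15}2+\frac16\log2T+2\log(16+\log2T)\Big).
$$
Therefore
$$
\sum_\rho|b_\rho|w_\rho\le d\Big(\frac16\log T+2\log\log T+11\Big).
$$
Since $a/2-1/6=\kappa/2$ and $1/\kappa\ge6$, combining this with \eqref{S} yields
$$
\sum_\rho(a-|b_\rho|)w_\rho\ge d\Big(\frac5\kappa-2\log\frac{10}{\kappa^2}-12\Big)\ge6d.
$$

If $|t_\rho|>T^2$, then $w_\rho\le(2/T)\,T^2/(T^4+t_\rho^2)$. By \eqref{S} with $x=T^2$, these zeros contribute less than $d$ to the last sum. For the remaining zeros we have $w_\rho\le1$ and, by $H(\theta)$, $a-|b_\rho|\ge0$. The proposition follows.
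\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{local} and the definition of $G_f$, it is enough to prove that
\begin{equation}\label{goal}
\log D\ge E_\theta(f)+C_f(q_1)+C_f(q_2)+\eta(\theta)d.
\end{equation}
We have $0\le f\le1$. Hence $E_\theta(f)\le d\log A_{1/2}<5.4d$ and $C_f(q)\le2\log q/(\sqrt q-1)<3.4$. So \eqref{goal} is trivial if $\Delta>e^{15}$, and we assume $\Delta\le e^{15}$.

The function $f(x)e^{-\eps x^2}$ is admissible for small $\eps>0$. As $\eps\to0$, the corresponding values of $E_\theta$ and $C_f(q_i)$ converge to those for $f$, by dominated and monotone convergence. We may therefore assume that $f$ and $f'$ have Gaussian decay. Apply \eqref{explicit} with $F(x)=f(x)/\cosh ax$, keeping only the primes $P_1$ and $P_2$. This gives
$$
\log D\ge E_\theta(f)+C_f(q_1)+C_f(q_2)+\sum_\rho\re\Phi(\rho).
$$

By Bochner's theorem, $f(x)=\mathbb E\,e^{iUx}$ for a real random variable $U$, and $\mathbb E|U|\le|f''(0)|^{1/2}<10$. For $|b|<a$ and real $t$,
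$$
\Phi(\tfrac12+b+it)=\frac\pi a\,\mathbb E\,\sec\frac{\pi(b+i(t+U))}{2a}.
$$
For $|x|<\pi/2$ and real $y$,
$$
\re\sec(x+iy)=\frac{\cos x\cosh y}{\cos^2x+\sinh^2y}\ge\frac{\cos x}{\cosh y}\ge\Big(1-\frac{2|x|}\pi\Big)e^{-|y|}.
$$
Jensen's inequality now gives
$$
\re\Phi(\tfrac12+b+it)\ge\frac\pi{a^2}(a-|b|)\exp\Big(-\frac\pi{2a}(|t|+10)\Big).
$$
By continuity this also holds for $|b|=a$. So every zero contributes a nonnegative amount. As $a>1/3$, a zero with $|t_\rho|\le T^2$ contributes at least $(a-|b_\rho|)e^{-5T^2}$. Proposition \ref{zeros} shows that
$$
\sum_\rho\re\Phi(\rho)\ge de^{-5T^2}\ge\eta(\theta)d,
$$
because $5T^2\le\exp(21\kappa^{-2})$. This proves \eqref{goal}.

\section{A user's guide to the new bounds}\label{guide}

In the corollaries below, $\Lambda$ is any $\Z$-order in a central division algebra of any degree $n\ge1$ over $K$. Taking $n=1$ gives statements about number fields.

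\begin{corollary}\label{asymptotic}
Let $5/6<\theta\le1$. There is an effectively computable $d_0(\theta)$ such that, if $d\ge d_0(\theta)$ and $K$ satisfies $H(\theta)$, then
$$
|d(\Lambda/\Z)|^{1/n^2}\ge\big(A_\theta e^{\eta(\theta)/2}\big)^{r_1}\big(B_\theta e^{\eta(\theta)/2}\big)^{2r_2}.
$$
In particular, both constants in \eqref{old} can be increased unconditionally.
\end{corollary}

\begin{proof}
Take $f(x)=e^{-\eps x^2}$ in Theorem \ref{main}. The first integral in $E_\theta(f)$ is at most $\eps d\int_0^\infty x^2dx/\sinh(x/2)<34\eps d$. The second is at most $\int_0^\infty e^{x/6-\eps x^2}dx$, which does not depend on $K$. Letting $\eps$ tend slowly to zero gives \eqref{new}, and the choice $\eps=\eta(\theta)/100$ gives the corollary.
\end{proof}

The next bound has no lower limit on the degree. It does not need the term $\eta(\theta)d$, and it exceeds $A_1^{r_1}B_1^{2r_2}$ once $d\ge2100$.

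\begin{corollary}
If $K$ satisfies $H(7/8)$, then $|d(\Lambda/\Z)|^{1/n^2}\ge79^{r_1}26^{2r_2}e^{-309}$.
\end{corollary}

\begin{proof}
Take $f(x)=e^{-x^2/256}$. Use $1-f(x)\le x^2/256$ and $\sech(3x/8)\le2e^{-3x/8}$. The first integral in $E_{7/8}(f)$ is then at most
$$
\frac{4d}{256}\sum_{k\ge0}(k+7/8)^{-3}+\frac{4r_1}{256}(7/8)^{-3}\le\frac{7d+6r_1}{256}.
$$
The last term of $E_{7/8}(f)$ is at most $4\int_\R e^{x/8-x^2/256}dx=64e\sqrt\pi<309$ in absolute value. Finally, $83.92\,e^{-13/256}>79$ and $26.89\,e^{-7/256}>26$.
\end{proof}

\subsection{Consequences for minimum determinants}

Let $K$ be totally complex of degree $d=2m$. Choose one embedding $\A\hookrightarrow M_n(\C)$ above each infinite place. The image $L$ of $\Lambda$ is a lattice of full rank in $M_{n\times nm}(\C)$. Its minimum determinant is $1$ and its covolume is $2^{-mn^2}|d(\Lambda/\Z)|^{1/2}$, so that $\delta(L)=(2^{dn^2}/|d(\Lambda/\Z)|)^{1/4n}$; compare \cite{VHO} and \cite[Section VII-B]{LSV}. Corollary \ref{asymptotic} has the following consequence.

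\begin{corollary}
If $5/6<\theta\le1$, $K$ satisfies $H(\theta)$ and $2m\ge d_0(\theta)$, then
$$
\delta(L)^{1/nm}\le(2/B_\theta)^{1/2}e^{-\eta(\theta)/4}.
$$
\end{corollary}

The factor $(2/B_\theta)^{1/2}$ is $0.2989\ldots$ for $\theta=1$ and $0.2726\ldots$ for $\theta=7/8$.

\subsection{How far the bounds are from optimal}

Given a zero-free half-plane, the exponential rate for algebras is exactly the rate for their centers. This follows from the standard argument for finding small primes; see \cite{FSW} for related consequences of such half-planes.

\begin{proposition}\label{upper}
Suppose that $K$ satisfies $H(\theta)$ for some $\theta<1$. For every possible degree $n$ and set of ramified real places, there is a central division algebra over $K$ whose maximal orders satisfy
$$
D\le|d(\Lambda/\Z)|^{1/n^2}\ll_\theta D(\log3D)^{2/(1-\theta)}.
$$
\end{proposition}

\begin{proof}
By Theorem \ref{local}, it suffices to show that $q_2\ll_\theta(\log3D)^{1/(1-\theta)}$. Fix a nonzero smooth even function $g\ge0$ supported in $[-1,1]$, and let $x_0\ge2$. Consider the change in \eqref{explicit} when $g(x-x_0)+g(x+x_0)$ is added to $F$. The left side does not change.

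The integral against $\cosh(x/2)$ changes by $\gg e^{x_0/2}$. The other integrals change by $O(d)$, and $d\ll\log3D$ by Minkowski's bound. The terms for $P_1$ change by $O(1)$. The sum over zeros changes by $O\big(e^{ax_0}\sum_\rho(1+t_\rho^2)^{-1}\big)$, which is $O(e^{ax_0}\log3D)$ by \eqref{stark} at $s=2$. If $e^{(1-\theta)x_0}$ is a sufficiently large constant times $\log3D$, some prime other than $P_1$ must therefore contribute. Its norm is at most $e^{x_0+1}$.
\end{proof}

Hajir, Maire and Ramakrishna \cite{HMR} constructed towers of totally complex fields with $\Delta<78.43$. Granting the theorem of \cite{Liu}, for each fixed $n$ the lower limit of $|d(\Lambda/\Z)|^{1/n^2d}$ over totally complex centers, as $d\to\infty$, is thus strictly greater than $B_{7/8}=26.89\ldots$ and at most $78.43$.

The natural goal is to prove the GRH rates $A_{1/2}$ and $B_{1/2}$ with no hypothesis, and we have not achieved this. Nor have we shown that $A_\theta$ and $B_\theta$ can be increased when $\theta\le5/6$. That threshold equals $\frac12+2\cdot\frac16$ and enters only through the exponent in Theorem \ref{weyl}. Reaching every $\theta>1/2$ by our method would require a Lindel\"of bound in $t$ that is uniform in the degree.

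\begin{thebibliography}{99}

\bibitem{FOV} E. Bayer-Fluckiger, F. Oggier and E. Viterbo, ``Algebraic lattice constellations: bounds on performance,'' \emph{IEEE Trans. Inf. Theory}, vol. 52, pp. 319--327, 2006.

\bibitem{CW} X. Chang and H. Wang, ``An exhaustion-aware product moment and zero-free half-planes for Hecke $L$-functions,'' arXiv:2611.00924, 2026.

\bibitem{CT} Cureton and Thorner, ``A quasi-Riemann hypothesis for Dedekind zeta functions,'' Hexagon preprint 2610.00200, version 2, 2026.

\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, ``Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields,'' arXiv:2610.18491, 2026.

\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, ``Cutting towers of number fields,'' arXiv:1901.04354, 2019.

\bibitem{HB78} D. R. Heath-Brown, ``The twelfth power moment of the Riemann zeta-function,'' \emph{Quart. J. Math.}, vol. 29, pp. 443--462, 1978.

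\bibitem{HB88} D. R. Heath-Brown, ``The growth rate of the Dedekind zeta-function on the critical line,'' \emph{Acta Arith.}, vol. 49, pp. 323--339, 1988.

\bibitem{HB92} D. R. Heath-Brown, ``Zero-free regions for Dirichlet $L$-functions, and the least prime in an arithmetic progression,'' \emph{Proc. London Math. Soc.}, vol. 64, pp. 265--338, 1992.

\bibitem{LSV} B. Linowitz, M. Satriano and R. Vehkalahti, ``A non-commutative analogue of the Odlyzko bounds and bounds on performance for space-time lattice codes,'' arXiv:1408.4630, 2014.

\bibitem{Lit} J. E. Littlewood, ``On the zeros of the Riemann zeta-function,'' \emph{Proc. Cambridge Philos. Soc.}, vol. 22, pp. 295--318, 1924.

\bibitem{Liu} B. Liu, ``Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis,'' arXiv:2610.26835, 2026.

\bibitem{Odl} A. M. Odlyzko, ``Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results,'' \emph{J. Th\'eor. Nombres Bordeaux}, vol. 2, pp. 119--141, 1990.

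\bibitem{OAI} OpenAI, ``The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$,'' preprint, github.com/openai/math, 2026.

\bibitem{Poitou} G. Poitou, ``Sur les petits discriminants,'' \emph{S\'eminaire Delange--Pisot--Poitou}, 18e ann\'ee, exp. 6, 1976/77.

\bibitem{Rad} H. Rademacher, ``On the Phragm\'en--Lindel\"of theorem and some applications,'' \emph{Math. Z.}, vol. 72, pp. 192--204, 1959.

\bibitem{Reiner} I. Reiner, \emph{Maximal Orders}. Academic Press, 1975.

\bibitem{Stark} H. M. Stark, ``Some effective cases of the Brauer--Siegel theorem,'' \emph{Invent. Math.}, vol. 23, pp. 135--152, 1974.

\bibitem{VHLR} R. Vehkalahti, C. Hollanti, J. Lahtonen and K. Ranto, ``On the densest MIMO lattices from cyclic division algebras,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, pp. 3751--3780, 2009.

\bibitem{VHO} R. Vehkalahti, C. Hollanti and F. Oggier, ``Fast-decodable asymmetric space-time codes from division algebras,'' \emph{IEEE Trans. Inf. Theory}, vol. 58, pp. 2362--2385, 2012.

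\end{thebibliography}

\end{document}
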